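\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introQ}[introthm]{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\rR}{\mathfrak{R}}
\newcommand{\cU}{\mathcal{U}}
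\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tp}{\mathsf{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pbw}{pbw}
\DeclareMathOperator{\End}{End}

\title{A counterexample to Duflo's conjecture on Lie pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a Lie algebra $\fg$ and a subalgebra $\fh$, Duflo conjectured in 1986 that the centre of the algebra of invariant differential operators on the half-densities of $G/H$ is isomorphic to the Poisson centre of $S(\fg/\fh)^{\fh}$.
We disprove this conjecture.
Lifting an invariant symbol to an invariant operator is a splitting problem over the Chevalley--Eilenberg algebra of $\fh$, and its answer depends on this base.
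Using pairs of quadrics in $\PP^5$, we find a symbol which lifts over a subalgebra of codimension one, but not over the whole isotropy algebra.
A rigidity property of Segre products then yields a pair, with $\dim\fg=81$ and $\dim\fh=33$, for which the two algebras are commutative and are not isomorphic.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A celebrated theorem of Duflo \cite{Duflo77} states that, for every finite-dimensional Lie algebra $\fg$, the algebra $S(\fg)^{\fg}$ is isomorphic to the centre of $\cU(\fg)$.
At the 1986 Katata conference \cite{Duflo86}, he proposed an extension of this theorem to all homogeneous spaces.
Let $(\fg,\fh)$ be a Lie pair, that is, a finite-dimensional complex Lie algebra together with a subalgebra.
Denote by $\rho=\frac12\tr\ad_{\fg/\fh}$ the character of $\fh$ attached to half-densities.
For a character $\lambda$ of $\fh$, write $\fh_\lambda=\{X-\lambda(X):X\in\fh\}$ and
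\[
\cP_\lambda=\big(S(\fg)/S(\fg)\fh_\lambda\big)^{\fh},\qquad
\cD_\lambda=\big(\cU(\fg)/\cU(\fg)\fh_{\lambda+\rho}\big)^{\fh}.
\]
The first space is a Poisson algebra and the second is an algebra of invariant differential operators on $G/H$.
\emph{Duflo's conjecture} asserts that the Poisson centre of $\cP_\lambda$ and the centre of $\cD_\lambda$ are isomorphic algebras.
For the diagonal pair $(\fg\oplus\fg,\fg)$, it reduces to Duflo's theorem.

The conjecture has been studied for several classes of pairs.
Lichnerowicz \cite{Lich} and Duflo \cite{Duflo79} proved that $\cD_0$ is commutative for symmetric pairs.
Rouvi\`ere \cite{Rouviere} treated solvable symmetric spaces, and Cattaneo--Torossian \cite{CT} applied Kontsevich's quantization to general ones.
For reductive group actions, Knop \cite{Knop} described the centre through a Harish-Chandra homomorphism.
The nilpotent case is closely related to the conjectures of Corwin--Greenleaf \cite{CG}.
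For arbitrary pairs, Liao--Sti\'enon--Xu \cite{LiaoSX} proved a Kontsevich--Duflo theorem for the cohomology of polyvector fields and polydifferential operators, which does not compare the two centres above.
We know of no earlier counterexample.

This paper answers the following question.

\begin{introQ}\label{introQ}
Is the Poisson centre of $\cP_\lambda$ always isomorphic to the centre of $\cD_\lambda$?
Is this true at least when $\lambda=0$ and both algebras are commutative?
\end{introQ}

Our starting point is an obstruction that appears in the theory of Kapranov $L_\infty[1]$ algebras.
A Poincar\'e--Birkhoff--Witt (PBW) map identifies $S(\fg/\fh)$ with $\cU(\fg)/\cU(\fg)\fh$, but it need not respect the actions of $\fh$.
Calaque--C\u{a}ld\u{a}raru--Tu \cite{CCT} and Laurent-Gengoux--Sti\'enon--Xu \cite{LSX} showed that the defect is governed by an Atiyah class.
Recently, Bandiera--Seol--Sti\'enon--Xu \cite{BSSX} recast the removal of this defect as the splitting of an exact sequence of DG modules over $\rR=(\Lambda^\bullet\fh^\vee,d_{\mathrm{CE}})$.
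They observed that the answer depends on the base: the sequence always splits over the ground field, although it may fail to split over $\rR$.

A similar dependence on the base occurs for a single symbol.
We exhibit a symbol whose sequence splits after the base is changed to the Chevalley--Eilenberg algebra of a subalgebra of codimension one.
The obstruction over $\rR$ is then read off from the action of one element on an explicit operator.
Throughout the paper $\lambda=0$, and we write $\cP(\fg,\fh)$ and $\cD(\fg,\fh)$ for $\cP_0$ and $\cD_0$.

\begin{introthm}[Theorem~\ref{thm:obstruction}]\label{introB}
There is a Lie pair $(\fg_1,\fh_1)$ with an invariant $\sigma\in S^5(\fg_1/\fh_1)^{\fh_1}$ which is not the symbol of any element of $\cD(\fg_1,\fh_1)$.
\end{introthm}

This does not yet answer Question~\ref{introQ}, since the conjectured isomorphism is not required to respect any filtration or grading.
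To close the gap, we show that a graded algebra $B$ can be recovered from the \emph{ungraded} Segre product
\[
\Sigma(B)=\bigoplus_{d\geq0}B_d\otimes\CC[y_1,y_2]_d ,
\]
under mild hypotheses (Theorem~\ref{thm:segre}).
Since Segre products can be realized by enlarging a Lie pair, we obtain our main result.

\begin{introthm}[Theorem~\ref{thm:main}]\label{introC}
There is a Lie pair $(\fg,\fh)$, with $\dim\fg=81$ and $\dim\fh=33$, such that
\begin{enumerate}
\item the Poisson bracket of $\cP(\fg,\fh)$ vanishes;
\item the algebra $\cD(\fg,\fh)$ is commutative;
\item the $\CC$-algebras $\cP(\fg,\fh)$ and $\cD(\fg,\fh)$ are not isomorphic.
\end{enumerate}
In particular, Duflo's conjecture is false.
\end{introthm}

The pair is defined over $\mathbb{Q}$, so the conjecture fails for real Lie groups as well.
Apart from standard facts, the proof relies on one published result, the description by Beauville--Etesse--H\"oring--Liu--Voisin \cite{BEHLV} of the symmetric tensors on an intersection of two quadrics.
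The example was suggested by the quantization of Hitchin's system \cite{BD}, as explained in Remark~\ref{rem:opers}.
It has no bearing on the conjecture for symmetric pairs or for solvable Lie algebras.

\section{Invariant operators and their symbols}

All vector spaces and algebras are over $\CC$.

\subsection{Basic notions}

Let $(\fg,\fh)$ be a Lie pair, and let
\[
M=\cU(\fg)/\cU(\fg)\fh_\rho
\]
with generator $v$, the class of $1$.
We let $\fh$ act on $M$ by $X\cdot m=Xm-\rho(X)m$, so that $X\cdot(Dv)=[X,D]v$ for $D\in\cU(\fg)$.
The PBW filtration $F_\bullet M$ is stable under this action, and $\gr M=S(\fg/\fh)$.
By definition,
\[
\cP=\cP(\fg,\fh)=S(\fg/\fh)^{\fh},\qquad \cD=\cD(\fg,\fh)=M^{\fh}.
\]
For $m\in\cD$, right multiplication $Dv\mapsto Dm$ is a well-defined $\fg$-endomorphism of $M$.
Evaluation at $v$ thus identifies $\End_{\fg}(M)^{\mathrm{op}}$ with $\cD$, and this gives the product of $\cD$.
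Taking symbols yields an injective morphism of algebras $\gr\cD\to\cP$.
In particular, $\cD$ is a domain.

Up to passing to the opposite algebra, $\cD$ is the algebra of $\fg$-invariant differential operators on half-densities on the germ of $G/H$ at its base point; see \cite{Koornwinder}.
Formal transposition is therefore an anti-involution $*$ of $\cD$, which multiplies symbols of degree $n$ by $(-1)^n$.
The next lemma is the parity argument of \cite{Lich,Duflo79}.

\begin{lemma}\label{lem:parity}
If $\cP$ is concentrated in even degrees, then its Poisson bracket vanishes and $\cD$ is commutative.
\end{lemma}

\begin{proof}
The first assertion holds because the bracket has degree $-1$.
A nonzero element of $\cD$ with $m^*=-m$ would have a symbol of odd degree.
Hence $*$ is the identity, and an algebra whose identity map reverses products is commutative.
\end{proof}

\subsection{The obstruction class and change of base}

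Let $\rR=(\Lambda^\bullet\fh^\vee,d_{\mathrm{CE}})$.
For an $\fh$-module $N$, denote by $\rR\otimes N$ its Chevalley--Eilenberg complex, which is a DG $\rR$-module.
Choose a PBW map $\pbw:S(\fg/\fh)\to M$, that is, a filtered linear isomorphism inducing the identity on symbols.
Given a nonzero $\varphi\in\cP$ of degree $n$, the space $M_\varphi=F_{n-1}M+\CC\pbw(\varphi)$ is an $\fh$-module.
We obtain an exact sequence of DG $\rR$-modules
\begin{equation}\label{eq:ses}
0\to\rR\otimes F_{n-1}M\to\rR\otimes M_\varphi\to\rR\to0 .
\end{equation}
Let $o(\varphi)\in H^1(\fh,F_{n-1}M)$ be the class of the cocycle $X\mapsto X\cdot\pbw(\varphi)$.
The following elementary criterion parallels the linearization criterion of \cite{BSSX}.

\begin{lemma}\label{lem:split}
The following are equivalent:
\begin{enumerate}
\item $\varphi$ is the symbol of an element of $\cD$;
\item the sequence \eqref{eq:ses} splits as a sequence of DG $\rR$-modules;
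\item $o(\varphi)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
An $\rR$-linear section is determined by its value at $1$, which has the form $\pbw(\varphi)-m$ with $m\in F_{n-1}M$.
The section is a cochain map exactly when this value is $\fh$-invariant, that is, when $X\cdot\pbw(\varphi)=X\cdot m$ for all $X\in\fh$.
\end{proof}

\begin{proposition}\label{prop:base}
Let $(\fg_0,\fh_0)$ be a Lie pair, and let $\fa$ be an abelian Lie algebra of derivations of $\fg_0$ preserving $\fh_0$.
Set $\fg=\fg_0\rtimes\fa$ and $\fh=\fh_0\rtimes\fa$.
\begin{enumerate}
\item We have $\cP(\fg,\fh)=\cP(\fg_0,\fh_0)^{\fa}$ and $\cD(\fg,\fh)=\cD(\fg_0,\fh_0)^{\fa}$.
\item Suppose that $\fa=\CC u$, and that $\varphi\in\cP(\fg,\fh)$ has degree $n$ and is the symbol of $\widehat\varphi\in\cD(\fg_0,\fh_0)$.
Then $o(\varphi)=0$ if and only if $u\cdot\widehat\varphi\in u\cdot F_{n-1}\cD(\fg_0,\fh_0)$.
\end{enumerate}
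\end{proposition}

\begin{proof}
Since $\fg/\fh=\fg_0/\fh_0$, the character $\rho$ of $\fh$ restricts to that of $\fh_0$.
By the PBW theorem, the two pairs have the same module $M$, and $a\in\fa$ acts on it by $a\cdot(Dv)=a(D)v$ for $D\in\cU(\fg_0)$.
This proves (i).
The elements of $\cD(\fg_0,\fh_0)$ with symbol $\varphi$ form the coset $\widehat\varphi+F_{n-1}\cD(\fg_0,\fh_0)$, so (ii) follows from (i) and Lemma~\ref{lem:split}.
\end{proof}

\section{A Lie pair associated with pairs of quadrics}

\subsection{The pair}

Let $e_1,\dots,e_6$ be the standard basis of $\CC^6$.
Denote by $E_{ab}$ the matrix units and by $\epsilon_a$ the diagonal weights.
Let $V=S^2\CC^6\oplus S^2\CC^6$, and write $Q_{ab}=Q_{ba}$ and $A_{ab}=A_{ba}$ for the element $e_ae_b$ of the first and second summand.
These are the coordinate functions on the space $V^\vee$ of pairs $(Q,A)$ of symmetric bilinear forms on $\CC^6$.
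We have
\[
[E_{ab},Q_{cd}]=\delta_{bc}Q_{ad}+\delta_{bd}Q_{ca},
\]
and likewise for $A$.
We use the index ranges
\[
h,i,k\in\{1,2,3\},\qquad j,l\in\{2,3\},\qquad \alpha\in\{4,5,6\}.
\]
Repeated indices $j$, $l$ and $\alpha$ are summed, except in the proof of Lemma~\ref{lem:onto}.

Let $\fp\subset\fsl_6$ be the stabilizer of the flag $\langle e_1\rangle\subset\langle e_1,e_2,e_3\rangle$, and let $\fn$ be its nilradical.
The opposite nilradical $\bar\fn$ is spanned by the $E_{j1}$ and the $E_{\alpha i}$.
Let $W\subset V$ be the span of $A_{11}$ and the six elements $Q_{hi}$; it is $\fp$-stable.
Regarding $V$ as an abelian Lie algebra, define
\[
\fg_0=\fsl_6\ltimes V,\qquad \fh_0=\fp\ltimes W .
\]
Let $u$ be the derivation of $\fg_0$ with $u(\fsl_6)=0$, $u(Q_{ab})=0$ and $u(A_{ab})=Q_{ab}$.
It is nilpotent and preserves $\fh_0$.
Set
\[
\fg_1=\fg_0\rtimes\CC u,\qquad \fh_1=\fh_0\rtimes\CC u .
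\]
These have dimensions $78$ and $32$.
For $r=0,1$, we abbreviate $\cP(\fg_r,\fh_r)$ and $\cD(\fg_r,\fh_r)$ to $\cP^r$ and $\cD^r$.

On the diagonal matrices of $\fsl_6$, the trace on $\bar\fn$ is $-8\epsilon_1-5(\epsilon_2+\epsilon_3)$.
The trace on $V/W$ is opposite to the trace on $W$, so it equals $-6\epsilon_1-4(\epsilon_2+\epsilon_3)$.
Hence
\begin{equation}\label{eq:rho}
\rho=-7\epsilon_1-\tfrac92(\epsilon_2+\epsilon_3),
\end{equation}
and $\rho$ vanishes on $\fn$, on $W$ and on $u$.

Let $C=S(V/W)$.
Then $S(\fg_0/\fh_0)=S(\bar\fn)\otimes C$, and $M\cong\cU(\bar\fn)\otimes C$ through $D\otimes c\mapsto Dcv$.
The degree in $\bar\fn$ will be called the \emph{order}, and the degree in $C$ the \emph{$V$-degree}.
The algebra $\cP^0$ is graded by both, and $\cD^0$ is graded by the $V$-degree.

Let $w\in C$ be the determinant of the $3\times3$ matrix $(Q_{i\alpha})$, and let $q^{\alpha i}$ be the cofactor of $Q_{i\alpha}$.
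The following identities hold in $C$, where $X(c)$ denotes the action of a matrix $X$ on $c$:
\begin{equation}\label{eq:rules}
\begin{aligned}
Q_{h\alpha}q^{\alpha i}&=\delta_{hi}w, & E_{hk}(q^{\alpha i})&=\delta_{hk}q^{\alpha i}-\delta_{hi}q^{\alpha k},\\
E_{\alpha4}(q^{\alpha i})&=-2q^{4i}, & E_{34}(q^{\alpha i})&=0 .
\end{aligned}
\end{equation}
The element $w$ is $\fh_1$-invariant.
The symbol we shall study is $\sigma=\sigma_1\sigma_2\in S^5(\fg_0/\fh_0)$, where
\[
\sigma_1=E_{31}A_{12}-E_{21}A_{13},\qquad
\sigma_2=E_{\alpha3}q^{\alpha2}-E_{\alpha2}q^{\alpha3}.
\]

\subsection{Lifting the symbol over $\fh_0$}

It costs nothing to replace $\rho$ by the character
\[
\chi_\kappa=-7\epsilon_1-(4+\kappa)(\epsilon_2+\epsilon_3),\qquad\kappa\in\CC .
\]
By \eqref{eq:rho}, we have $\rho=\chi_{1/2}$.
In this subsection, $v$ denotes the generator of $\cU(\fg_1)/\cU(\fg_1)(\fh_1)_{\chi_\kappa}$.
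We extend the action of $\fsl_6$ on this module to $\mathfrak{gl}_6$ by setting $E_{aa}v=\chi_\kappa(E_{aa})v$.
For $c\in C$, put
\[
\Xi(c)=(E_{\alpha3}\,q^{\alpha2}-E_{\alpha2}\,q^{\alpha3})\,c\,v ,
\]
and define
\begin{align*}
t_2&=E_{31}\Xi(A_{12})-E_{21}\Xi(A_{13}), &
t_1&=(E_{\alpha1}\,q^{\alpha l}A_{1l}-E_{\alpha l}\,q^{\alpha1}A_{1l})\,v,\\
t_1'&=E_{j1}\,q^{\alpha j}A_{1\alpha}\,v, &
t_0&=q^{\alpha1}A_{1\alpha}\,v .
\end{align*}

\begin{proposition}\label{prop:lift}
The element
\[
\widehat\sigma=t_2+\kappa\,t_1+(1-\kappa)\,t_1'+\kappa(1-\kappa)\,t_0
\]
has symbol $\sigma$, satisfies $X\widehat\sigma=\chi_\kappa(X)\widehat\sigma$ for all $X\in\fh_0$, and
\begin{equation}\label{eq:anomaly}
u\,\widehat\sigma=\kappa(1-\kappa)\,wv .
\end{equation}
\end{proposition}

\begin{proof}
Each of $t_2,t_1,t_1',t_0$ has weight $\chi_\kappa+\epsilon_1+\dots+\epsilon_6$.
Each is killed by the factors $\fsl_2$ and $\fsl_3$ of the Levi subalgebra of $\fp$, because its indices are either contracted or antisymmetrized.
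The Levi subalgebra and the elements $E_{12}$, $E_{34}$, $A_{11}$, $Q_{33}$ generate $\fh_0$.
It therefore suffices to compute the action of these four elements and of $u$.
Write
\begin{gather*}
z_1=q^{\alpha2}A_{1\alpha}v,\qquad
z_2=E_{31}q^{4l}A_{1l}v,\qquad
z_3=E_{j1}q^{4j}A_{13}v,\\
z_4=q^{41}A_{13}v,\qquad
z_5=q^{\alpha l}A_{1l}A_{1\alpha}v .
\end{gather*}
We claim that the action is given by the following table.
\[
\begin{array}{c|cccc}
 & t_2 & t_1 & t_1' & t_0\\ \hline
E_{12} & -\kappa\,\Xi(A_{13}) & \Xi(A_{13}) & \kappa z_1 & -z_1\\
E_{34} & -\kappa z_2-(1-\kappa)z_3 & z_2-(1-\kappa)z_4 & z_3 & z_4\\
A_{11} & 2z_5 & -2z_5 & -2z_5 & 0\\
Q_{33} & 0&0&0&0\\
u & 0&0&0& wv
\end{array}
\]
Combining the columns with coefficients $1,\kappa,1-\kappa,\kappa(1-\kappa)$ gives zero in the first four rows and \eqref{eq:anomaly} in the last.
To verify the table, we commute the acting element to the right and use \eqref{eq:rules}.

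\emph{The row $E_{12}$.}
This element kills $\Xi(A_{1l})$, since $A_{11}=0$ in $C$.
We have $[E_{12},E_{31}]=-E_{32}$ and $[E_{12},E_{21}]=E_{11}-E_{22}$.
The element $E_{11}-E_{22}$ acts on both $\Xi(A_{13})$ and $z_1$ by $2-7+(4+\kappa)=\kappa-1$.
Moreover,
\[
E_{32}\Xi(A_{12})=\Xi(A_{13}),\qquad E_{32}\,q^{\alpha3}A_{1\alpha}v=-z_1 .
\]
This gives the entries for $t_2$ and $t_1'$.
Those for $t_1$ and $t_0$ follow from $[E_{12},E_{\alpha1}]=-E_{\alpha2}$ and $E_{12}(q^{\alpha1})=-q^{\alpha2}$.

\emph{The row $E_{34}$.}
This element commutes with $E_{j1}$, and
\[
[E_{34},E_{\alpha i}]=\delta_{4\alpha}E_{3i}-\delta_{i3}E_{\alpha4}.
\]
For $c\in\{A_{12},A_{13}\}$, we obtain
\begin{align*}
E_{34}\Xi(c)&=E_{33}\,q^{42}cv-E_{\alpha4}\,q^{\alpha2}cv-E_{32}\,q^{43}cv\\
&=\big(-\kappa\,q^{42}c+q^{42}E_{33}(c)-q^{43}E_{32}(c)\big)v ,
\end{align*}
where the coefficient $-\kappa$ arises as $1-(4+\kappa)+2+1$.
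Thus
\[
E_{34}\Xi(A_{12})=-(\kappa\,q^{42}A_{12}+q^{43}A_{13})v,\qquad
E_{34}\Xi(A_{13})=(1-\kappa)\,q^{42}A_{13}v ,
\]
which gives the entry for $t_2$.
The first term of $t_1$ is sent to $z_2$, while
\[
E_{34}E_{\alpha l}\,q^{\alpha1}A_{1l}v
=E_{32}\,q^{41}A_{12}v+E_{33}\,q^{41}A_{13}v-E_{\alpha4}\,q^{\alpha1}A_{13}v
\]
equals $\big(1-(2+\kappa)+2\big)z_4=(1-\kappa)z_4$.
The last two entries follow from $E_{34}(A_{1\alpha})=\delta_{4\alpha}A_{13}$.

\emph{The row $A_{11}$.}
We have $[A_{11},E_{j1}]=-2A_{1j}$, $[A_{11},E_{\alpha1}]=-2A_{1\alpha}$ and $[A_{11},E_{\alpha l}]=0$.
This gives the last three entries, together with
\[
A_{11}t_2=-2A_{13}\Xi(A_{12})+2A_{12}\Xi(A_{13}).
\]
The right-hand side equals $2z_5$ because
\[
A_{1j}\Xi(c)=\Xi(A_{1j}c)-(\delta_{j3}q^{\alpha2}-\delta_{j2}q^{\alpha3})A_{1\alpha}cv .
\]

\emph{The row $Q_{33}$.}
The only nonzero commutator with $\bar\fn$ is $[Q_{33},E_{\alpha3}]=-2Q_{3\alpha}$.
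The resulting terms vanish, since $Q_{3\alpha}q^{\alpha1}=Q_{3\alpha}q^{\alpha2}=0$.

\emph{The row $u$.}
We have $u(A_{1l})=Q_{1l}=0$ in $C$, and $u(q^{\alpha i}A_{1\alpha})=\delta_{1i}w$.
\end{proof}

Passing to symbols, we see that $\sigma\in\cP^1$.

\subsection{The algebra of invariant symbols}

We identify $\fsl_6$ with its dual by the trace form, so that $E_{ab}$ becomes the function $\xi\mapsto\xi_{ba}$.
Then $S(\fg_0/\fh_0)$ is the algebra of polynomial functions on the vector space
\[
\cX=\{(\xi,Q,A):\ \xi\in\fn,\ Q_{hi}=0,\ A_{11}=0\}.
\]
The group $W$ acts on $\cX$ by the translations
\begin{equation}\label{eq:transl}
\xi\mapsto\xi+\beta Q+c\,e_1e_1^{\tp}A ,
\end{equation}
where $c\in\CC$ and $\beta$ is a symmetric matrix supported in the upper left $3\times3$ block.

Let $P\subset\SL_6$ be the parabolic subgroup with Lie algebra $\fp$, and set $\widetilde\cX=\SL_6\times_P\cX$.
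A point of $\widetilde\cX$ is a tuple $(\ell,\Pi,\xi,Q,A)$, where $\ell\subset\Pi\subset\CC^6$ have dimensions $1$ and $3$, and
\[
Q|_\Pi=0,\qquad A|_\ell=0,\qquad \xi(\CC^6)\subset\Pi,\qquad \xi(\Pi)\subset\ell,\qquad \xi(\ell)=0 .
\]
Every element of $\cP^0$ extends uniquely to an $\SL_6$-invariant function on $\widetilde\cX$.
For instance, $w$ is the determinant of the pairing $\Pi\times\CC^6/\Pi\to\CC$ induced by $Q$.
It satisfies $w^2=-\det Q$, and it changes sign under a matrix of determinant $-1$.
When $Q$ is nondegenerate, the two values of $w$ therefore correspond to the two families of isotropic $3$-spaces of $Q$.

We now produce further invariants by a construction of Manakov \cite{Manakov}.
Put $\Theta=Q+sA$ and $\mu=Q\xi-\xi^{\tp}Q$, and expand
\[
\det(\Theta+\varepsilon\mu)=f(s)+\varepsilon^2g(s)+O(\varepsilon^4),
\qquad f(s)=\sum_{n=0}^6f_ns^n,\quad g(s)=\sum_{n=0}^4g_ns^n .
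\]
All coefficients have $V$-degree $6$.
The $f_n$ have order $0$, the $g_n$ have order $2$, and $f_0=-w^2$.

\begin{lemma}
The functions $f_n$ and $g_n$ belong to $\cP^0$.
\end{lemma}

\begin{proof}
Invariance under $P$ is clear, and the term $\beta Q$ in \eqref{eq:transl} does not change $\mu$.
With $x=e_1$, the last term of \eqref{eq:transl} changes $\mu$ by a multiple of
\[
\nu=Qxx^{\tp}A-Axx^{\tp}Q=\Theta xx^{\tp}A-Axx^{\tp}\Theta .
\]
Since $g=-\frac12f\cdot\tr\big((\Theta^{-1}\mu)^2\big)$, the derivative of $g$ in this direction is a multiple of
\[
\tr(\Theta^{-1}\mu\Theta^{-1}\nu)=x^{\tp}A\Theta^{-1}\mu x-x^{\tp}\mu\Theta^{-1}Ax .
\]
Now $\xi x=0$, and $\xi^{\tp}Qx=0$ because $x$ and the image of $\xi$ lie in the isotropic space $\Pi$.
Hence $\mu x=0$, and the derivative vanishes.
\end{proof}

Let $\cY\subset\widetilde\cX$ be the subvariety defined by $\xi(\CC^6)\subset\ell$.
It is a vector bundle over $\SL_6/P$, hence irreducible.
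On $\cY$ we can write $\xi=xp^{\tp}$ with $x\in\ell$ and $p^{\tp}x=0$, and $\sigma$ vanishes.
Consider the morphism
\[
\Phi=(w,f_1,\dots,f_6,g_2,g_3,g_4):\cY\to\CC^{10}.
\]

\begin{lemma}\label{lem:onto}
The image of $\Phi$ contains every point at which the binary sextic $-w^2+f_1s+\dots+f_6s^6$ is nonzero and has at least five distinct roots in $\PP^1$.
In particular, the complement of the image has codimension at least two.
\end{lemma}

\begin{proof}
Factor the sextic as $\theta_1\cdots\theta_6$, with $\theta_n=b_n+sa_n$.
We can arrange that $\theta_1,\theta_2,\theta_3$ are pairwise non-proportional, and that the same holds for $\theta_4,\theta_5,\theta_6$.
Take $Q=\operatorname{diag}(b_n)$ and $A=\operatorname{diag}(a_n)$.
Choose $x=(x_1,x_2,x_3,0,0,0)$ with $\sum x_i^2\theta_i=0$ and all $x_i\neq0$.
Then $x$ is isotropic for $Q$ and $A$, and it lies in a $Q$-isotropic $3$-space $\Pi$.
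For $p=(0,0,0,p_4,p_5,p_6)$ and $\xi=xp^{\tp}$, the entries of $\mu$ above the diagonal are the $\mu_{i\alpha}=b_ix_ip_\alpha$.
Therefore
\[
g(s)=\Big(\theta_1\theta_2\theta_3\sum_i\frac{b_i^2x_i^2}{\theta_i}\Big)
\Big(\theta_4\theta_5\theta_6\sum_\alpha\frac{p_\alpha^2}{\theta_\alpha}\Big).
\]
The products $\theta_2\theta_3$, $\theta_1\theta_3$, $\theta_1\theta_2$ form a basis of the polynomials of degree at most two, and at most one $b_i$ vanishes.
Hence the first factor is nonzero.
Substituting $b_i=\theta_i-sa_i$ gives
\[
\sum_i\frac{b_i^2x_i^2}{\theta_i}=s^2\sum_i\frac{a_i^2x_i^2}{\theta_i},
\]
so the first factor is a nonzero multiple of $s^2$.
As $p$ varies, the second factor runs through all polynomials of degree at most two.
Thus $(g_2,g_3,g_4)$ takes every value.
Finally, applying the reflection $e_4\mapsto-e_4$ changes the sign of $w$ and preserves $f$ and $g$.
\end{proof}

We need the following result.

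\begin{theorem}[{\cite[Theorem~1.1]{BEHLV}}]\label{thm:BEHLV}
Let $Z\subset\PP^{n+2}$ be a smooth complete intersection of two quadrics, with $n\geq2$.
Then $H^0(Z,S^2T_Z)$ has dimension $n$, and the algebra of regular functions on $T^*Z$ is the symmetric algebra of $H^0(Z,S^2T_Z)$.
\end{theorem}

\begin{lemma}\label{lem:restrict}
The restriction to $\cY$ of any $\varphi\in\cP^0$ is a polynomial in the components of $\Phi$.
\end{lemma}

\begin{proof}
Fix $(w,f_1,\dots,f_6)$ such that $w\neq0$ and the sextic has six distinct roots.
The pairs $(Q,A)$ with this determinant are simultaneously diagonalizable, and they form a single $\SL_6$-orbit.
Fix one of them.
The threefold $Z=\{Q=A=0\}\subset\PP^5$ is smooth, and $w$ selects one family of isotropic $3$-spaces of $Q$.

The corresponding points of $\cY$ consist of a point $\ell\in Z$, a covector $\xi=xp^{\tp}\in T^*_\ell\PP^5$, and a member $\Pi\supset\ell$ of the selected family.
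For given $(\ell,\xi)$, the space $\Pi$ varies in a projective line, on which $\varphi$ is constant.
By \eqref{eq:transl}, the function $\varphi$ is also unchanged when multiples of $Qx$ and $Ax$ are added to $p$.
These two covectors span the conormal space of $Z$.
Hence $\varphi$ descends to a regular function on $T^*Z$.

In particular, $g_2,g_3,g_4$ descend to elements of $H^0(Z,S^2T_Z)$, which are linearly independent by Lemma~\ref{lem:onto}.
By Theorem~\ref{thm:BEHLV}, the function $\varphi$ on $T^*Z$ is a polynomial in them.
It follows that $\varphi$ is constant on the general fibres of $\Phi$, so that $\varphi|_{\cY}=\Phi^*(a/b)$ for coprime polynomials $a$ and $b$.
If $b$ were not constant, Lemma~\ref{lem:onto} would provide a point of the image of $\Phi$ with $b=0$ and $a\neq0$.
This contradicts $\Phi^*a=\varphi\cdot\Phi^*b$.
\end{proof}

\begin{lemma}\label{lem:divide}
If $\varphi\in\cP^0$ vanishes on $\cY$, then $\varphi\in\sigma\cP^0$.
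\end{lemma}

\begin{proof}
The polynomials $\sigma_1$ and $\sigma_2$ are irreducible, since they are linear in $\xi$ with coprime coefficients.
They are not proportional.
It suffices to show that $\varphi$ vanishes at a general zero of each of them in $\cX$, for the quotient $\varphi/\sigma$ is then automatically invariant.
Let $\eta$ be the $3\times3$ matrix with entries $\eta_{hi}=\xi_{h\alpha}q^{\alpha i}$, so that $\sigma_2=\eta_{32}-\eta_{23}$.

Suppose first that $\sigma_2=0$ and $w\neq0$.
The translation by $\beta Q$ replaces $\eta$ by $\eta+w\beta$.
Since $\eta_{23}=\eta_{32}$, we can choose the symmetric matrix $\beta$ so as to cancel the last two rows of $\eta$.
The translated point lies in $\cY$.
Hence $\varphi$ vanishes whenever $\sigma_2$ does.

Suppose next that $\sigma_1=\xi_{13}A_{12}-\xi_{12}A_{13}=0$ and $(A_{12},A_{13})\neq0$.
After a translation \eqref{eq:transl}, we have $\xi_{12}=\xi_{13}=0$, that is, $\xi(\Pi)=0$.
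Keep $(\Pi,\xi,Q,A)$ fixed and let $\ell$ vary on the conic $\{A=0\}\subset\PP(\Pi)$.
This gives a connected projective curve in $\widetilde\cX$, on which $\varphi$ is constant.
The bivector $\omega=\eta-\eta^{\tp}\in\Lambda^2\Pi$ depends on $(\xi,Q)$ in an $\SL(\Pi)$-equivariant way.
The linear equation $\ell\wedge\omega=0$ has a solution on the conic.
Moving this solution to $\langle e_1\rangle$ by an element of $\SL(\Pi)$, we reach a point of $\cX$ with $\sigma_2=0$.
Hence $\varphi$ vanishes on the curve.
\end{proof}

\begin{theorem}\label{thm:poly}
The algebra $\cP^0$ is the polynomial algebra on the eleven elements
\[
w,\ \sigma,\ f_1,\dots,f_6,\ g_2,\ g_3,\ g_4 .
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:onto}, the ten components of $\Phi$ are algebraically independent on $\cY$.
Since $\sigma\neq0$ vanishes on $\cY$, all eleven elements are algebraically independent.
Let $\varphi\in\cP^0$ be homogeneous of order $n$.
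By Lemmas~\ref{lem:restrict} and~\ref{lem:divide}, it is the sum of a polynomial of order $n$ in the components of $\Phi$ and of a product $\sigma\varphi'$, where $\varphi'\in\cP^0$ has order $n-2$.
We conclude by induction on $n$.
\end{proof}

\subsection{The obstruction over $\fh_1$}

By Theorem~\ref{thm:poly}, only $V$-degrees divisible by $3$ occur in $\cP^0$.
The same is then true of $\cD^0$.
From now on, we grade $\cP^r$ and $\cD^r$ by one third of the $V$-degree, and we indicate this grading by a subscript.
Thus $w$ and $\sigma$ have degree $1$, the remaining generators have degree $2$, and $\cP^r_0=\cD^r_0=\CC$.

\begin{theorem}\label{thm:obstruction}
For the pair $(\fg_1,\fh_1)$, the class $o(\sigma)$ is nonzero.
Moreover,
\[
\cP^1_1=\CC w\oplus\CC\sigma,\qquad \cD^1_1=\CC\,wv .
\]
\end{theorem}

\begin{proof}
Theorem~\ref{thm:poly} gives $\cP^0_1=\CC w\oplus\CC\sigma$, and $u$ kills both elements.
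By Proposition~\ref{prop:lift} with $\kappa=\frac12$, they are the symbols of $wv$ and $\widehat\sigma$, which belong to $\cD^0_1$.
Since $\gr\cD^0$ embeds in $\cP^0$, we obtain $\cD^0_1=\CC\,wv\oplus\CC\,\widehat\sigma$.
On this space,
\[
u\cdot wv=0,\qquad u\cdot\widehat\sigma=\tfrac14\,wv .
\]
As $u$ preserves the grading, all assertions follow from Proposition~\ref{prop:base}.
\end{proof}

\begin{remark}\label{rem:opers}
The following heuristic led to the example and plays no role in the proofs.
The threefold $Z$ is a moduli space of rank two bundles on a curve of genus two \cite{Newstead}.
A quadric of the pencil, together with one of its families of isotropic $3$-spaces, determines a point of this curve.
One may think of $\sigma$ as the residue of Hitchin's quadratic differential at that point, and of $u$ as a change of local coordinate.
After quantization \cite{BD}, the quadratic differential becomes a projective connection with a double pole, whose residue depends on the coordinate.
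The coefficient of the double pole is a Casimir eigenvalue of $\fsl_2$, which accounts for the factor $\kappa(1-\kappa)$ in \eqref{eq:anomaly}.
The same factor occurs in the theory of second-order operators on densities of Khudaverdian--Voronov \cite{KV}.
\end{remark}

\section{Application to Duflo's conjecture}

\subsection{Rigidity of Segre products}

The argument of this subsection reconstructs a graded algebra from divisorial ideals, as in the theory of Cox rings \cite{ADHL}.
We give a direct proof, since our algebras are not known to be noetherian.

\begin{definition}
A commutative graded domain $B=\bigoplus_{d\geq0}B_d$ with $B_0=\CC$ is \emph{admissible} if there are nonzero elements $a\in B_1$ and $b\in B_e$, with $e>0$, such that $B[a^{-1}]\cap B[b^{-1}]=B$.
\end{definition}

\begin{theorem}\label{thm:segre}
Let $B$ and $B'$ be admissible.
Assume that $B$ is a unique factorization domain of transcendence degree at least three.
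If $\Sigma(B)$ and $\Sigma(B')$ are isomorphic as $\CC$-algebras, then $B$ and $B'$ are isomorphic as graded algebras.
\end{theorem}

\begin{proof}
We first work with an arbitrary admissible algebra $B$.
Grade $T=B[y_1,y_2]$ by $\deg y_1=\deg y_2=-1$, so that $T_0=\Sigma(B)$.
Let $L$ be obtained from $T$ by inverting all nonzero homogeneous elements.
Then $L_0$ is the fraction field of $T_0$.

For $z\in L$ and integers $m_1,\dots,m_r$, we claim that
\begin{equation}\label{eq:hartogs}
z\,T_{m_1}\cdots T_{m_r}\subset T\quad\Longrightarrow\quad z\in T .
\end{equation}
Indeed, every $T_m$ contains a monomial in $a,y_1$ and a monomial in $b,y_2$.
The hypothesis therefore places $z$ in
\[
B[a^{-1}][y_1^{\pm1},y_2]\cap B[b^{-1}][y_1,y_2^{\pm1}]=T .
\]

Given a nonzero ideal $I$ of $T_0$ and $n\geq0$, put
\[
I^{(-n)}=\{z\in L_0: zI^n\subset T_0\},\qquad
I^{(n)}=\{z\in L_0: zI^{(-n)}\subset T_0\}.
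\]
Let $R(I)=\bigoplus_{n\in\ZZ}I^{(n)}t^n\subset L_0[t^{\pm1}]$.
It depends only on the ungraded algebra $T_0$ and on $I$.
Suppose that some nonzero $\gamma\in L_{-m}$ satisfies
\begin{equation}\label{eq:gcd}
zI^n\subset T\iff z\gamma^n\in T\qquad(z\in L_0,\ n\geq0).
\end{equation}
Then $I^{(-n)}=\gamma^{-n}T_{-mn}$, and \eqref{eq:hartogs} gives $I^{(n)}=\gamma^nT_{mn}$.
Hence $R(I)$ is isomorphic, as a graded algebra, to
\[
T^{[m]}=\bigoplus_{n\in\ZZ}T_{mn}t^n .
\]
Condition \eqref{eq:gcd} holds in two situations.
By \eqref{eq:hartogs}, it holds for $I=y_1T_1$, with $\gamma=y_1$ and $m=1$.
If $B$ is a unique factorization domain, it holds for every $I$, with $\gamma$ a greatest common divisor in $T$ of the elements of $I$.
Such a divisor is homogeneous, because it divides a nonzero homogeneous element.

Now let $B$ and $B'$ be as in the statement, and let $T'=B'[y_1,y_2]$.
An isomorphism $T'_0\to T_0$ carries $y_1T'_1$ to a nonzero ideal of $T_0$.
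We deduce an isomorphism of graded algebras $T'\cong T^{[m]}$ for some $m\in\ZZ$.

For a $\ZZ$-graded algebra $R$, let $R^-$ be its quotient by the radical of the ideal generated by all homogeneous elements of positive degree.
Define $R^+$ in the same way using negative degrees.
Then $(T')^-=\CC[y_1,y_2]$ and $(T')^+=B'$.
On the other hand,
\[
(T^{[m]})^-\cong
\begin{cases}
\bigoplus_{n\geq0}\CC[y_1,y_2]_{mn}&\text{if }m>0,\\
0&\text{if }m=0,\\
\bigoplus_{n\geq0}B_{|m|n}&\text{if }m<0 .
\end{cases}
\]
To see this for $m>0$, let $cy\in T^{[m]}$, where $c\in B$ is homogeneous of positive degree and $y$ is a monomial in $y_1,y_2$.
Its $m$-th power is the product of $c^m$ and $y^m$, which both lie in $T^{[m]}$, and $c^m$ has positive degree.
The case $m<0$ is symmetric, and for $m=0$ the element $t$ is a unit.

The case $m=0$ is thus impossible, and the case $m<0$ is excluded by the transcendence degree of $B$.
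For $m>0$, comparing dimensions in degree $-1$ gives $m+1=2$.
Hence $T'\cong T$, and $B'=(T')^+\cong T^+=B$.
\end{proof}

\subsection{The counterexample}

Let $Y=\CC y_1\oplus\CC y_2$ be an abelian Lie algebra.
Let $\tau$ be the derivation of $\fg_1\oplus Y$ which acts by $0$ on $\fsl_6\oplus\CC u$, by $1$ on $V$, and by $-3$ on $Y$.
Define
\[
\fg=(\fg_1\oplus Y)\rtimes\CC\tau,\qquad \fh=\fh_1\rtimes\CC\tau .
\]
Then $\dim\fg=81$ and $\dim\fh=33$.

\begin{theorem}\label{thm:main}
The Poisson bracket of $\cP(\fg,\fh)$ vanishes, and $\cD(\fg,\fh)$ is commutative.
The $\CC$-algebras $\cP(\fg,\fh)$ and $\cD(\fg,\fh)$ are not isomorphic.
\end{theorem}

\begin{proof}
Since $Y$ is central in $\fg_1\oplus Y$, the two algebras of the pair $(\fg_1\oplus Y,\fh_1)$ are $\cP^1[y_1,y_2]$ and $\cD^1[y_1,y_2]$.
Taking $\tau$-invariants, Proposition~\ref{prop:base} gives
\[
\cP(\fg,\fh)=\Sigma(\cP^1),\qquad \cD(\fg,\fh)=\Sigma(\cD^1).
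\]
An element of order $n$ in $\cP^1_d\otimes\CC[y_1,y_2]_d$ has degree $n+3d+d$ in $S(\fg/\fh)$, and $n$ is even by Theorem~\ref{thm:poly}.
The first two assertions therefore follow from Lemma~\ref{lem:parity}.
The algebra $\cD^1$ is commutative as well, since it embeds in $\Sigma(\cD^1)$ as $\bigoplus_d\cD^1_d\,y_1^d$.

We next check that $\cP^1$ and $\cD^1$ are admissible.
From the definition of $f$, we have $u(f_1)=6f_0$ and $u(f_2)=5f_1$.
Hence
\[
H=5f_1^2-12f_0f_2\in C
\]
is $\fh_1$-invariant.
The generic determinant $w$ is irreducible in $C$.
It does not divide $f_1$, by Lemma~\ref{lem:onto}, so $w$ and $H$ are coprime in $C$.
Both $S(\bar\fn)\otimes C$ and $M\cong\cU(\bar\fn)\otimes C$ are free $C$-modules through their second factor.
Multiplication by $w$ and by $H$ is injective and commutes with $\fh_1$.
On invariants, it coincides with the product by the corresponding element of $\cP^1$ or $\cD^1$.
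Suppose that $m$ and $m'$ are invariant and that $mH^N=m'w^N$.
Then $m=m''w^N$ for some $m''$, which is again invariant.
This proves admissibility, with $a=w$ and $b=H$.

Finally, $\cP^1$ is the kernel of the locally nilpotent derivation $u$ on the polynomial algebra $\cP^0$.
The function $\varphi\mapsto\max\{n:u^n\varphi\neq0\}$ is additive on products, so every factor of a nonzero element of $\cP^1$ lies in $\cP^1$.
Thus $\cP^1$ is a unique factorization domain.
It contains the algebraically independent elements $w$, $\sigma$ and $H$.

If $\Sigma(\cP^1)$ and $\Sigma(\cD^1)$ were isomorphic, Theorem~\ref{thm:segre} would give an isomorphism of graded algebras $\cP^1\cong\cD^1$.
This is impossible, since $\dim\cP^1_1=2$ and $\dim\cD^1_1=1$ by Theorem~\ref{thm:obstruction}.
\end{proof}

\end{document}
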